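# The Monotone Circuit Complexity of Planarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-planar graph stays non-planar when edges are added, so non-planarity can be computed by circuits without negation. We determine how large such circuits must be: the monotone circuit complexity of non-planarity on $n$-vertex graphs is $n^{\Theta(\log n)}$. The same bound holds for exceeding any fixed orientable genus and for the undirected two disjoint paths problem. The lower bound applies to every monotone circuit that separates planar graphs from graphs containing a subdivided clique of order $n^\gamma$, for a constant $\gamma>0$. We also show that containment of a fixed minor has monotone circuits of polynomial size if and only if that minor is planar. The bounds come from pebble games, in which logarithmically many pebbles are necessary and sufficient to expose a crossing. Finally, we deduce that non-planarity and the undirected two disjoint paths problem cannot be expressed in Datalog with inequalities, even with arbitrary built-in relations.

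## 1 Introduction

Monotone circuits are among the strongest models of computation for which we can prove unconditional lower bounds. In 1985 Razborov showed that the clique problem needs monotone circuits of superpolynomial size [13], and Alon and Boppana made the bound exponential [3]. Razborov also proved a lower bound of $n^{\Omega(\log n)}$ for perfect matching [14], so negation can be essential even for problems solvable in polynomial time. In 1988 Tardos showed that the gap can be exponential [20]. Recently Cavalar, Göös, Riazanov, Sofronova and Sokolov proved that it is exponential for matching itself [5].

Other basic graph problems do not need negation. Connectivity, the existence of a cycle and the existence of an odd cycle all have monotone circuits of polynomial size. It is natural to ask on which side planarity falls. Planarity can be tested in linear time [8], and its complement is monotone. The same question arises for containment of a fixed minor and for the disjoint paths problem with a fixed number of paths. Both are monotone, and both are solvable in polynomial time by the work of Robertson and Seymour [16]. To our knowledge, neither a superpolynomial lower bound nor a quasi-polynomial upper bound was known, even for non-planarity or for two paths. One difficulty is that the arguments for clique and matching use dense graphs as negative inputs, whereas planar graphs are sparse.

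In Section 3 we answer the question for planarity. The monotone circuit complexity of non-planarity is $n^{\Theta(\log n)}$, and the same holds for every fixed orientable genus.

Both bounds concern a player who claims to have a crossing-free drawing of a non-planar graph, but has to show only a few pieces of it at a time. For the upper bound, we use constantly many pebbles to replace a constant fraction of the claimed drawing by an actual path. After logarithmically many steps the claim is refuted. For the lower bound, we build a gadget of size $2^{O(k)}$ that hides a crossing from $k$ pebbles. It contains two copies of the gadget for $k-1$ pebbles, and when all pebbles gather in one copy, the crossing moves to the other. We then replace every curve by many parallel lanes and name the vertices at random. This preserves planarity and gives enough independence for a circuit lower bound.

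The last step uses Razborov's approximation method with robust sunflowers in the sense of Rossman [18]. We choose their kernels by the spreadness argument of Alweiss, Lovett, Wu and Zhang [4], and we organize the approximation as in [5]. The principle that lower bounds on width yield lower bounds for monotone circuits is due to Garg, Göös, Kamath and Sokolov [6]; see [10] for a proof by sunflowers. Those theorems produce a constraint satisfaction function tailored to a given formula. We need a version whose negative inputs are planar, and we prove it from scratch.

Our upper bound uses a variant of the existential pebble game of Kolaitis and Vardi [9]. Related local arguments about curves occur in Nguyen and Cook's proof of the discrete Jordan curve theorem in weak arithmetic [12]. The complexity of finding a crossing of two curves is studied in [1, 7].

In Section 4 we turn to minors and disjoint paths. The complement of a proper minor-closed class has monotone circuits of polynomial size exactly when the class omits some planar graph. The two disjoint paths problem again has complexity $n^{\Theta(\log n)}$. Section 5 draws the consequences for Datalog.

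## 2 Preliminaries

**Graphs.** Graphs are finite, simple and undirected, and $[n]=\{1,\dots,n\}$. Logarithms are binary unless a base is shown. A *branch vertex* is a vertex of degree at least three. The *genus* of a graph is the least genus of an orientable surface in which it embeds.

We use two theorems of Robertson and Seymour. First, a minor-closed class that omits a planar graph has bounded treewidth [15]. Second, every minor-closed class $\mathcal C$ has finitely many excluded minors [17]. By the standard translation from minors to subdivisions, there is then a finite set of graphs, the *obstructions* of $\mathcal C$, such that $G\notin\mathcal C$ if and only if $G$ contains a subdivision of an obstruction. For planar graphs this is Kuratowski's theorem.

**Rotation systems.** A *rotation system* specifies a cyclic order of the edges at each vertex. The gaps between consecutive edges are *corners*, and each corner belongs to exactly one boundary walk, called a *face*. A rotation system of a connected graph with $f$ faces has the genus $h$ given by $|V|-|E|+f=2-2h$. We use the following standard facts [11].

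- The genus of a connected graph is the least genus of its rotation systems.
- Restricting a rotation system to a connected subgraph does not increase its genus.
- Inserting an edge, possibly subdivided, between two corners merges their faces if these are different, and splits their common face otherwise.

**Circuits.** A graph on $[n]$ is given by $\binom n2$ Boolean variables. A *monotone circuit* is built from these variables and the constants $0,1$ by binary AND and OR gates. Its *size* is the number of gates, including inputs. The *monotone circuit complexity* of a property is the least size of a monotone circuit that decides it on graphs on $[n]$. A graph with fewer than $n$ vertices is padded with isolated vertices when necessary.

**Games.** A *partial embedding* of a graph $A$ in a graph $G$ is an injective partial map from $V(A)$ to $V(G)$ that sends adjacent vertices to adjacent vertices. We view it as a set of pairs.

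A *$k$-strategy from $A$ to $G$ with base $p_0$* is a non-empty set of partial embeddings containing $p_0$, called *positions*, such that every position $p$ satisfies:

- **(S1)** Every $q$ with $p_0\subseteq q\subseteq p$ is a position.
- **(S2)** If $|p\setminus p_0|<k$, then every vertex of $A$ is in the domain of some position containing $p$.

The strategy is *two-sided* if every position $p$ also satisfies:

- **(S3)** If $|p\setminus p_0|<k$, then every vertex of $G$ is in the image of some position containing $p$.

We call $k$ the number of *pebbles*. The vertices in the domain of $p_0$ are *frozen*. A vertex $a$ of $A$ *uses* a vertex $v$ of $G$ if some position maps $a$ to $v$. The following operations are immediate from the definition.

1. Suppose $k\geq1$ and $a$ uses $v$. We *freeze $a$ at $v$* by keeping only the positions that contain $(a,v)$ and adding this pair to the base. This gives a $(k-1)$-strategy, which is two-sided if the original one was.
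2. We may replace $A$ by a subgraph, restricting all positions. This gives a $k$-strategy.
3. Suppose a path $W$ of $G$ joins the images of two non-adjacent frozen vertices, and no vertex of $A$ uses an inner vertex of $W$. We may add a copy of $W$ between these two vertices of $A$, with all new vertices frozen on $W$. This gives a $k$-strategy.

**Lemma 2.1.** *Let $A$ have $n$ vertices, let $p_0$ be an injective partial map from $V(A)$ to $[n]$, and let $k\ge1$. There is a monotone circuit of size $n^{O(k)}$ that accepts a graph $G$ on $[n]$ if and only if there is a two-sided $k$-strategy from $A$ to $G$ with base $p_0$. In particular, it accepts if $p_0$ extends to an embedding of $A$ in $G$.*

*Proof.* Let $\Pi$ be the set of injective partial maps that extend $p_0$ by at most $k$ pairs, so $|\Pi|=n^{O(k)}$. Initially keep the members that are partial embeddings. For each member, this condition is a conjunction of input variables.

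In every later round, keep $p$ if it was kept in the previous round and satisfies (S1)–(S3) with respect to the maps kept in that round. This is a conjunction of disjunctions of values already computed. The process is stable after $|\Pi|$ rounds, and a strategy exists exactly if $p_0$ survives.

For the last statement, an embedding of $A$ in $G$ is a bijection, so its restrictions that contain $p_0$ form a two-sided strategy. ∎

## 3 Planarity

In this section we prove our main result. The case $g=0$ is non-planarity.

**Theorem 3.1.** *For every fixed $g\ge0$, the property of having genus greater than $g$ has monotone circuit complexity $n^{\Theta(\log n)}$.*

### 3.1 The power of monotone circuits

We first show that logarithmically many pebbles detect genus.

**Lemma 3.2.** *For every graph $F$ there is a constant $c_F$ with the following property. Let $n\ge2$, and let $A$ be a subdivision of $F$ with at most $n$ vertices. If there is a $k$-strategy from $A$ to a graph $G$, with any base and with $k\ge c_F\log n$, then the genus of $G$ is at least the genus of $F$.*

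*Proof.* We may assume that $F$ is not planar. Add edges to $G$ to make it connected without changing its genus, and fix a rotation system of minimum genus.

We first make $A$ connected. Suppose $A$ is the disjoint union of non-empty graphs $A_1$ and $A_2$. Freeze a vertex in each, and take a path $W$ in $G$ from the first image to the second. Let $v_2$ be the first vertex of $W$ used by a vertex of $A_2$, and freeze such a vertex at $v_2$. Then let $v_1$ be the last vertex before $v_2$ used by a vertex of $A_1$, and freeze such a vertex at $v_1$. The vertices between $v_1$ and $v_2$ are unused, so we can add this subpath to $A$. Repeat until $A$ is connected.

Next freeze all branch vertices of $A$ and their neighbours. Whenever these are frozen, we call $A$ *anchored*. An anchored graph inherits a rotation system from $G$, since the cyclic order at any other vertex is unique. Let $h$ be the genus of this rotation system. It is at least the genus of $F$. It is at most $|E(F)|$, because $A$ has the same cycle rank as $F$. The number of pebbles spent so far is bounded in terms of $F$.

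As long as $A$ has several faces, delete an edge with different faces on its two sides. This preserves connectivity and $h$. We are left with one face.

**Claim 3.3.** *Suppose $A$ is connected and anchored, has one face and genus $h\ge1$, and has $u\ge1$ unfrozen vertices. At the cost of five pebbles, we can replace it by a connected anchored graph with one face, genus $h$, and at most $(1-\frac1{12h})u$ unfrozen vertices.*

*Proof.* Deleting a vertex of degree one changes neither the number of faces nor the genus, so assume that there is none. A *thread* is a path or cycle that starts and ends at branch vertices and whose inner vertices have degree two. Since $|E(A)|-|V(A)|=2h-1$, there are at most $4h-2$ branch vertices and at most $6h-3$ threads.

Some thread $R$ therefore contains $u_R\ge u/(6h)$ unfrozen vertices. Let $z$ be a median one, so that at most $u_R/2$ of them lie on either side of $z$. Freeze $z$.

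Let $A^-$ be obtained by deleting the inner vertices of $R$. Inserting $R$ into $A^-$ leaves only one face. Hence $A^-$ has exactly two faces, and the two ends of $R$ are attached in corners of different faces.

Take a path in $G$ from the image of $z$ to the image of an end of $R$. Let $v$ be its first vertex that is used by a vertex $c$ of $A^-$, and let $W$ be the initial segment ending at $v$. By injectivity, $W$ has at least one edge. Freeze $c$ at $v$, and freeze the neighbours of $c$ in $A^-$. This costs at most three pebbles, as $A$ is anchored.

No vertex of $A^-$ uses a vertex of $W-v$. In particular, the last edge of $W$ is not the image of an edge of $A^-$ at $c$. Its place in the cyclic order at $v$ thus determines a corner of $A^-$ at $c$, and so one of the two faces.

Traverse $R$ from the end that is attached in the *other* face. Let $a$ be the first inner vertex of $R$ that uses a vertex $v'$ of $W-v$. Then $a$ equals or precedes $z$. Freeze $a$ at $v'$, and keep only $A^-$ and the part of $R$ up to $a$.

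No remaining vertex uses an inner vertex of the subpath of $W$ from $v'$ to $v$. Add a copy of this subpath between $a$ and $c$, and call the result $A'$. If $a$ and $c$ are already adjacent, their edge is the first edge of $R$. Its image differs from the last edge of $W$, because the two enter different faces. In that case the subpath has an inner vertex, so it can still be added exactly as in operation 3.

The graph $A'$ arises from $A^-$ by inserting a subdivided edge between its two faces. So $A'$ has one face, and in particular it is connected. It has the same value of $|E|-|V|$ as $A$, and hence genus $h$. Its only possible new branch vertex is $c$, so it is anchored. Finally, at least $u_R/2$ unfrozen vertices were deleted or frozen, and none were added. ∎

After $O(h\log n)$ applications of the claim, every vertex is frozen. The base is then an embedding of a connected graph in $G$ whose inherited rotation system has genus $h$. Thus $G$ has genus at least $h$. ∎

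**Theorem 3.4.** *For every fixed $g$, the property of having genus greater than $g$ has monotone circuits of size $n^{O(\log n)}$.*

*Proof.* The graphs of genus at most $g$ have finitely many obstructions. Up to isomorphism, these have $n^{O(1)}$ subdivisions with at most $n$ vertices. For each subdivision, padded to $n$ vertices, take the circuit of Lemma 2.1 with empty base and with $k=O(\log n)$ as required by Lemma 3.2. Take the disjunction of these circuits.

A graph of genus greater than $g$ contains one of the subdivisions and is accepted. Every accepted graph has genus greater than $g$ by Lemma 3.2. ∎

### 3.2 The limits of monotone circuits

For the lower bound we use a game in which a pebble holds a whole curve.

**Definition 3.5.** A *board* for a graph $H$ is a plane graph $B$ with $V(H)\subseteq V(B)$. The vertices of $H$ are called *hubs*. A *route* for an edge of $H$ is a path in $B$ between its ends with no hub as an inner vertex. A *routing* assigns routes to some edges of $H$ so that no two routes share an inner vertex. Its *size* is the number of routed edges.

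A *$k$-scheme* is a non-empty set $\mathcal R$ of routings of size at most $k$ that is closed under restriction and has the following extension property: for every $\rho\in\mathcal R$ of size less than $k$ and every $e\in E(H)$, some member of $\mathcal R$ extends $\rho$ and routes $e$.

A *$k$-crossover* consists of a triangulated disc $D$, a graph $H$ for which $D$ is a board, and a $k$-scheme $\mathcal R$, such that:

- **(C1)** $H$ consists of two disjoint paths, from $s_1$ to $t_1$ and from $s_2$ to $t_2$. The *terminals* $s_1,s_2,t_1,t_2$ lie on the boundary of $D$ in this counterclockwise order. All other hubs lie in the interior.
- **(C2)** Every member of $\mathcal R$ extends to a routing of all edges of $H$ but one, whose routes meet the boundary only in their ends. This extension need not belong to $\mathcal R$.

The two paths cannot both be routed completely. Nevertheless, crossovers exist for every $k$.

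**Lemma 3.6.** *For every $k\ge0$ there is a $k$-crossover with at most $10^{6(k+1)}$ vertices.*

*Proof.* For $k=0$, let $D$ be the wheel with rim $s_1s_2t_1t_2$, let $H$ have the edges $s_1t_1$ and $s_2t_2$, and let $\mathcal R=\{\emptyset\}$.

Now take two copies $(D^i,H^i,\mathcal R^i)$, $i=1,2$, of a $k$-crossover, with terminals $s_1^i,s_2^i,t_1^i,t_2^i$. Place them disjointly inside a new counterclockwise cycle $s_1s_2t_1t_2$. Add edges to triangulate the inside of this cycle, and then subdivide barycentrically seven times. Call the result $D$. We identify each path with its subdivided version. A barycentric subdivision multiplies the number of vertices by at most six, so
$$|V(D)|\le 6^7\bigl(2|V(D^1)|+4\bigr)\le10^6\,|V(D^1)|.$$

Let $H$ consist of $H^1$, $H^2$ and the six edges
$$s_as_a^1,\qquad t_a^1s_a^2,\qquad t_a^2t_a\qquad(a=1,2).$$
Then (C1) holds. An *$i$-frame* is a routing of $E(H)\setminus E(H^i)$ whose routes, apart from their ends, lie in the open annulus between the boundaries of $D$ and $D^i$.

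**Claim 3.7.** *Let $\{i,j\}=\{1,2\}$. Every $\sigma\in\mathcal R^j$ is contained in an $i$-frame.*

*Proof.* Reversing both paths exchanges the roles of the copies and preserves the cyclic order of the terminals. So assume $i=1$ and $j=2$. By (C2), extend $\sigma$ within $D^2$ to all edges of $H^2$ except one edge $e$. Seven routes are still missing.

We use one barycentric subdivision for each of them. Indeed, let $S$ be a subgraph of a triangulated disc that contains the boundary cycle, and consider two vertices on a common inner face of $S$. The triangles in that face are connected through edges not in $S$. Passing through barycentres of triangles and midpoints of such edges, we can join the two vertices inside the face. It therefore suffices to show that the ends of each missing route lie on a common face in the annulus when its turn comes.

Start with the boundary cycles of $D$ and $D^1$, the vertices of $H^2$, and the routes already chosen. Inside the annulus this is a forest that touches neither cycle, so there is a single face in the annulus. Route, in this order,
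$$e,\qquad t_1^1s_1^2,\qquad t_2^1s_2^2,\qquad s_1s_1^1.$$
Each route joins two different components of the drawing, so it does not split the face. Afterwards the drawing is connected and the face is an open disc. The two paths of $H^2$ now hang from $t_1^1$ and $t_2^1$, with free ends $t_1^2$ and $t_2^2$.

The boundary walk of the face goes from $s_1$ counterclockwise around $D$, then to $s_1^1$, then clockwise around $D^1$ and the two hanging paths, and back to $s_1$. It visits
$$s_2,\quad t_1,\quad t_2,\quad t_2^2,\quad t_1^2,\quad s_2^1$$
once each, in this order. The remaining edges $t_2^2t_2$, $t_1^2t_1$ and $s_2s_2^1$ join nested pairs of this list. They can therefore be routed one after another. ∎

In particular, frames of both kinds exist. Let $\mathcal R$ consist of all routings of size at most $k+1$ that are contained in $\sigma\cup\varphi$ for some $i$, some $\sigma\in\mathcal R^i$ and some $i$-frame $\varphi$. This set is non-empty and closed under restriction. Extending $\sigma$ within $D^i$ proves (C2).

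For the extension property, let $\rho\subseteq\sigma\cup\varphi$ have size at most $k$, and let $e\in E(H)$. We may take $\sigma$ to be the restriction of $\rho$ to $E(H^i)$. There are three cases.

1. If $e\notin E(H^i)$, use the route $\varphi(e)$.
2. If $e\in E(H^i)$ and $\sigma$ has size less than $k$, extend $\sigma$ in $\mathcal R^i$.
3. If $e\in E(H^i)$ and $\sigma$ has size $k$, then $\rho=\sigma$. By Claim 3.7, $\rho$ is contained in a $(3-i)$-frame. This frame routes $e$, and we use its route.

Thus $\mathcal R$ is a $(k+1)$-scheme. ∎

Next we replace every route by many parallel routes of equal length.

**Lemma 3.8.** *Let $B$ be a board with at most $b$ vertices, let $m\ge3$, and put $L=7bm^2$. There is a board $B^*$ with the same hubs and at most $28b^2m^3$ vertices, in which every route of $B$ has $m$ associated routes, called its* lanes, *such that:*

1. *Every lane has the same ends as its route and exactly $L$ inner vertices.*
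2. *For every routing in $B$, all lanes of all its routes are pairwise internally disjoint.*

*If $B$ lies in a disc and meets its boundary only in hubs, then so does $B^*$, with the hubs in the same places.*

*Proof.* Replace each non-hub vertex of degree $d$ by a cylindrical grid with $m$ concentric cycles and $dm$ spokes. Divide its outer cycle into $d$ blocks of $m$ consecutive *ports*, one block for each incident edge, in the order of the drawing. At a hub, all ports are the hub itself.

Replace each edge by $m$ parallel *links* between the corresponding ports. A link between ports $x$ and $y$ consists of a new path $xa_1\cdots a_L$ and all edges $a_iy$. It can be traversed with any number of inner vertices from $1$ to $L$. These replacements can be made without crossings, arbitrarily close to the original drawing. There are at most $6bm^2$ grid vertices and at most $3bm$ links, which gives the size bound.

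Any two blocks of a grid are joined by $m$ disjoint paths. To see this, number their spokes $1,\dots,m$ and $j+1,\dots,j+m$, where $j\ge m$. The $i$-th path follows spoke $m+1-i$ to the $i$-th cycle from the outside, follows that cycle in the increasing direction to spoke $j+i$, and returns along this spoke.

Concatenating these paths with links gives $m$ internally disjoint lanes for each route. If a lane uses one inner vertex in each of its links, it has at most $6bm^2+3bm\le L$ inner vertices. Lengthen it in its first link to have exactly $L$. Distinct routes of a routing share neither inner vertices nor edges, so their lanes use different grids and links. ∎

We now turn a scheme into a circuit lower bound.

**Lemma 3.9.** *Let $n$ be sufficiently large, let $b=\lfloor n^{1/40}\rfloor$, and let $1\le w\le\log b$ be an integer. Let $H$ be a graph with $V(H)\subseteq[n]$ and at most $2b$ edges that has a $2w$-scheme in a board $B$ with at most $b$ vertices. Let $B^*$ be given by Lemma 3.8 for $m=b^5$.*

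*Suppose a monotone circuit accepts all subdivisions of $H$ and rejects all copies of $B^*$ on $[n]$, where in both cases the hubs keep their names. Then its size is at least $b^w/4$.*

*Proof.* Let $\mathcal R$ be the scheme. Orient the edges of $H$, and put $X=[n]\setminus V(H)$ and $U=X^L$. We use two random inputs.

- Choose $x\colon E(H)\to U$ uniformly. Let $A_x$ be the union, over all edges $e=aa'$, of the walks $a,x(e),a'$.
- Choose $y\colon V(B^*)\setminus V(H)\to X$ uniformly, and extend it by the identity on hubs. Let $G_y$ be the image of $B^*$ under $y$.

Loops are discarded. Each experiment draws $O(b^{17})$ names from a set of size at least $b^{40}-b$. So with probability $1-o(1)$ no name is repeated. In that case the circuit accepts $A_x$ and rejects $G_y$, respectively.

A *term* is a map $\alpha\colon J\to U$ with $J\subseteq E(H)$ and $|J|\le2w$. Its *size* is $|J|$. Under $y$, the inner vertices of each lane *spell* a word in $U$. We say that:

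- $\alpha$ *holds in $x$* if $\alpha\subseteq x$;
- $\alpha$ *holds in $y$* if there is $\rho\in\mathcal R$ with domain $J$ such that, for each $e\in J$, some lane of $\rho(e)$ spells $\alpha(e)$.

In both senses the empty term always holds, and every restriction of a term that holds also holds. A family of terms holds if one of its members does.

Put $\theta=4w/b^3$. A family is *sparse* if, for every $J$, it contains at most a $\theta^{|J|}$ fraction of $U^J$. For a sparse family,
$$\Pr_x[\text{some member of size } j \text{ holds in } x]\le(2b\theta)^j\le b^{-j}.\tag{1}$$

**Claim 3.10.** *For every family $\mathcal A$ of terms there is a sparse family $\mathcal A'$ such that every member of $\mathcal A$ has a restriction in $\mathcal A'$, and*
$$\Pr_y[\mathcal A'\text{ holds and }\mathcal A\text{ does not}]\le b^{-w}.$$

*Proof.* Suppose the current family violates sparsity at $J$. For a term $\kappa$ with domain $K\subseteq J$, let $\delta(\kappa)$ be the fraction of its extensions to $J$ that belong to the family. Choose $\kappa$ to maximize $\delta(\kappa)\theta^{|K|}$. This quantity exceeds $\theta^{|J|}$ for the empty term. Hence $K\ne J$ and $\delta:=\delta(\kappa)>0$. By maximality,
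$$\delta(\kappa\cup\beta)\le\delta\,\theta^{-|I|}\qquad\text{for all }I\subseteq J\setminus K\text{ and }\beta\in U^I.\tag{2}$$

Replace all members containing $\kappa$ by $\kappa$, and repeat. Every added term is a restriction of a current member. So no proper extension of $\kappa$ ever reappears, and $\kappa$ is never chosen again. The process thus ends with a sparse family $\mathcal A'$.

We bound the error of one step. Fix $\rho\in\mathcal R$ with domain $K$, and fix one lane of each of its routes. These lanes spell $\kappa$ with probability $|U|^{-|K|}$. Condition on this event, and extend $\rho$ to some $\rho'\in\mathcal R$ with domain $J$. By Lemma 3.8, the lanes of the routes $\rho'(e)$ with $e\in J\setminus K$ still spell independent uniform words.

Divide these lanes into $b^2$ groups, each containing $q=b^3$ lanes for every $e\in J\setminus K$. Consider one group and put $d=|J\setminus K|$. A *selection* picks one lane of the group for each such $e$. It *succeeds* if the spelled words extend $\kappa$ to a member of the family before the step. The number $Z$ of successful selections has expectation $q^d\delta$.

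Two selections that agree exactly on $I$ both succeed with probability
$$\mathbb E_{\beta\in U^I}\bigl[\delta(\kappa\cup\beta)^2\bigr]\le\delta^2\theta^{-|I|},$$
by (2) and because $\delta(\kappa\cup\beta)$ has mean $\delta$. There are at most $q^{2d-|I|}$ such ordered pairs. Since $d\le2w$ and $q\theta=4w$,
$$\mathbb E[Z^2]\le(\mathbb EZ)^2\Bigl(1+\frac1{q\theta}\Bigr)^d\le2(\mathbb EZ)^2.$$
The Cauchy–Schwarz inequality gives $\Pr[Z>0]\ge1/2$. A successful selection makes the old family hold, with $\rho'$ as a witness. The groups are independent, so the old family fails with conditional probability at most $2^{-b^2}$.

If $\mathcal A'$ holds and $\mathcal A$ does not, then at some step $\kappa$ holds and the old family does not. Take a union bound over steps, routings $\rho$ and choices of lanes. For a fixed routing with domain $K$ and fixed lanes, at most $|U|^{|K|}$ steps are relevant, and each contributes at most $|U|^{-|K|}2^{-b^2}$. The total is therefore at most $|\mathcal R|\,m^{2w}\,2^{-b^2}$.

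A routing is determined by recording, for each edge of $B$, which edge of $H$ is routed through it, if any. Hence $|\mathcal R|\le(2b+1)^{3b}$, and the total is at most $2^{O(b\log b)-b^2}\le b^{-w}$. ∎

We assign a family $\mathcal A_g$ to every gate $g$, working from the inputs to the output. First form a preliminary family:

- For an edge variable, take all terms of size one whose walk traverses that edge.
- For the constants $0$ and $1$, take $\emptyset$ and $\{\emptyset\}$.
- For an OR gate, take the union of the two preceding families.
- For an AND gate, take all unions of two compatible terms, one from each preceding family.

Apply Claim 3.10, and then discard all terms of size greater than $w$. The result is $\mathcal A_g$. It is sparse, and the discarding ensures that the unions at AND gates have size at most $2w$.

Call $x$ *bad* if some discarded term holds in it. Call $y$ *bad* if the event of Claim 3.10 occurs at some gate. By (1) and the claim, each gate contributes at most $b^{-w}$ to either probability. Induction over the gates shows:

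- If $x$ is not bad and $g$ accepts $A_x$, then $\mathcal A_g$ holds in $x$. At AND gates we use that two restrictions of $x$ are compatible.
- If $y$ is not bad and $\mathcal A_g$ holds in $y$, then $g$ accepts $G_y$. At inputs we use that the image of a lane lies in $G_y$. At AND gates we use that holding passes to restrictions.

Suppose the circuit has size less than $b^w/4$. Then the family of the output gate holds in $x$ with probability at least $3/4-o(1)$. By (1), its non-empty terms contribute at most $1/(b-1)$. So it contains the empty term, and it holds in every $y$. The circuit then accepts $G_y$ with probability at least $3/4$, a contradiction. ∎

**Theorem 3.11.** *There is $\gamma>0$ such that the following holds for all large $n$. If a monotone circuit rejects all planar graphs on $[n]$ and accepts all graphs on $[n]$ that contain a subdivided clique of order at least $n^\gamma$, then its size is at least $n^{\gamma\log n}$.*

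*Proof.* Put
$$b=\lfloor n^{1/40}\rfloor,\qquad \ell=\lfloor b^{1/10}\rfloor,\qquad w=\lfloor\tfrac1{24}\log_{10}b\rfloor.$$
Draw $K_\ell$ with straight edges in general position. Choose disjoint small discs around its at most $\ell^4$ crossings. Subdivide the edges where they meet the boundaries of the discs, and replace the contents of each disc by a $2w$-crossover from Lemma 3.6.

This gives a subdivision $H$ of $K_\ell$ and a board with at most $\ell+10^6\ell^4b^{1/2}\le b$ vertices. The graph $H$ has at most $b+\ell^2\le2b$ edges.

Consider the routings of size at most $2w$ that route edges outside the discs by themselves and whose restriction to each crossover belongs to its scheme. They form a $2w$-scheme. All copies of $B^*$ are planar, so Lemma 3.9 gives the lower bound $b^w/4=n^{\Omega(\log n)}$. Any sufficiently small $\gamma$ works. ∎

Complete graphs have unbounded genus, so Theorems 3.4 and 3.11 together prove Theorem 3.1.

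## 4 Minors and disjoint paths

### 4.1 Minor-closed classes

Theorem 3.11 applies to every proper minor-closed class that contains all planar graphs. For the remaining classes, we show that constantly many pebbles suffice in the two-sided game.

**Lemma 4.1.** *Let $A$ and $G$ have $n$ vertices. Suppose $A$ has maximum degree at most $\Delta$ and at most $c$ components that contain an edge, and $G$ has treewidth at most $\tau$. If there is a two-sided $\bigl(c+(\tau+1)(\Delta+1)\bigr)$-strategy from $A$ to $G$, then $A$ is isomorphic to a subgraph of $G$.*

*Proof.* Freeze one vertex in each component of $A$ that contains an edge. Fix a rooted tree decomposition of $G$ of width at most $\tau$.

From the root downwards, choose for each node $z$ a position $p_z$ whose image contains the bag of $z$. Its domain consists of the frozen vertices, the preimages of the bag, and the neighbours of these preimages. To pass to a child, retain the preimages of the common vertices of the two bags and their neighbours, and then apply (S3) and (S2). At most $(\tau+1)(\Delta+1)$ pairs outside the base are needed.

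The bags containing a vertex $v$ form a subtree, and the following values do not depend on the choice of $z$ in that subtree:
$$\phi(v)=p_z^{-1}(v),\qquad \nu(v,a)=p_z(a)\quad\text{for each neighbour $a$ of }\phi(v).$$
The vertex $v'=\nu(v,a)$ is adjacent to $v$, so some bag contains both. Evaluating at that bag gives $\phi(v')=a$ and $\nu(v',\phi(v))=v$. Consequently, for every edge $aa'$ of $A$, there is a perfect matching in $G$ between $\phi^{-1}(a)$ and $\phi^{-1}(a')$.

A frozen vertex has exactly one preimage under $\phi$. Hence so does every non-isolated vertex of $A$, and these preimages embed all components that contain an edge. Map the isolated vertices to the remaining vertices of $G$. ∎

**Theorem 4.2.** *Let $\mathcal C$ be a minor-closed class that does not contain all graphs. If $\mathcal C$ omits some planar graph, then non-membership in $\mathcal C$ has monotone circuits of polynomial size. Otherwise its monotone circuit complexity is $n^{\Omega(\log n)}$.*

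*Proof.* In the first case $\mathcal C$ has bounded treewidth. Take the disjunction of the circuits of Lemma 2.1, with empty base, over all $n^{O(1)}$ subdivisions of obstructions, each padded to $n$ vertices. These subdivisions have bounded degree and boundedly many components that contain an edge. By Lemma 4.1, a constant number of pebbles ensures that no member of $\mathcal C$ is accepted. Every other graph contains one of the subdivisions and is accepted.

In the second case $\mathcal C$ omits all sufficiently large cliques, and Theorem 3.11 applies. ∎

**Corollary 4.3.** *Containment of a fixed graph $F$ as a minor has monotone circuits of polynomial size if and only if $F$ is planar.*

### 4.2 Disjoint paths

In the *$r$ disjoint paths problem*, distinct vertices $s_1,t_1,\dots,s_r,t_r\in[n]$ are fixed. The question is whether the input graph has pairwise vertex-disjoint paths joining $s_i$ to $t_i$ for all $i$.

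We use the two paths theorem of Seymour [19] and Thomassen [21] in the following form. If the answer for $r=2$ is negative, then edges can be added to $G$ so that it has an induced subgraph $G_0$ with two properties:

- $G_0$ has a plane drawing with outer cycle $s_1s_2t_1t_2$.
- The neighbourhood $N(K)$ of each component $K$ of $G-V(G_0)$ is a triangle of $G_0$.

**Theorem 4.4.** *The two disjoint paths problem has monotone circuit complexity $n^{\Theta(\log n)}$. The lower bound holds for every fixed number $r\ge2$ of paths.*

*Proof.* For the lower bound, choose $b$ and $w$ as in Theorem 3.11 and take a single $2w$-crossover. Delete its boundary edges and its non-terminal boundary vertices, which no route of the scheme uses. Then $B^*$ lies in a disc with $s_1,s_2,t_1,t_2$ on the boundary in this order, so it is a negative instance. Every subdivision of $H$ is a positive instance, and Lemma 3.9 applies. For $r>2$, fix variables so that each additional pair forms an isolated edge.

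For the upper bound, let $k=\lceil c_{K_5}\log(n+1)\rceil\ge1$. Consider the at most $n^2$ graphs $A$, up to isomorphism fixing the terminals, that consist of two disjoint paths with the prescribed ends and have at most $n$ vertices. Pad each to $n$ vertices. Take the circuit of Lemma 2.1 with $6k$ pebbles and with the identity on the terminals as base, and form the disjunction over all $A$. Every positive instance is accepted.

Suppose a negative instance $G$ is accepted because of $A$. Adding edges to $G$ preserves the two-sided strategy, so assume that $G$ has the form given above. For each ordered pair $(v,v')$ of adjacent vertices of $G_0$ and each $2\le j\le n$, add to $G_0$ a new path $P(v,v',j)$ of length $j$ from $v$ to $v'$. Drawing these paths close to the corresponding edges gives a plane graph $G_1$ with the terminals on its outer face.

**Claim 4.5.** *There is a $k$-strategy from the unpadded graph $A$ to $G_1$ whose base is the identity on the terminals.*

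*Proof.* Let $Y\subseteq V(A)$ contain the terminals. A position $p$ of the given strategy *covers* $Y$ if $Y$ is contained in its domain, and its image contains $N(K)$ for every component $K$ of $G-V(G_0)$ that meets $p(Y)$.

Suppose $p$ covers $Y$, and let $a\in Y$ with $p(a)\in K$. In each direction from $a$, its path contains one of the three preimages of $N(K)$. Otherwise we could retain these preimages and walk from $a$ to the end of the path with two more pebbles. By injectivity the image would never leave $K$, and a terminal would be mapped into $K$.

Let $a^-$ and $a^+$ be the nearest such preimages before and after $a$. Let $i$ and $j$ be the distances in $A$ from $a^-$ to $a$ and to $a^+$. Define $\hat p(a)$ as the $i$-th inner vertex of $P(p(a^-),p(a^+),j)$. For $a\in Y$ with $p(a)\in V(G_0)$, put $\hat p(a)=p(a)$.

The map $\hat p\colon Y\to V(G_1)$ is injective, since an image on a new path determines $a^-$ and $i$. It also preserves edges. This is clear when both images under $p$ lie in $G_0$. If $p(a)\in K$, then a neighbour of $a$ in $Y$ is either one of $a^-,a^+$, or is mapped into $K$ and has the same two nearest preimages.

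The maps $\hat p$, over all $p$ and $Y$, satisfy (S1). Each value $\hat p(a)$ is determined by at most four pairs of $p$. To add a vertex to $Y$, retain only these pairs, apply (S2) once, and apply (S3) at most three times. As long as $Y$ has at most $k$ non-terminals, this needs at most $4k$ pebbles. So (S2) holds as well. ∎

Add the cycle $s_1s_2t_1t_2$ to $A$. Add a new vertex adjacent to all four terminals to both $A$ and $G_1$, and add the pair of new vertices to every position. We obtain a $k$-strategy from a subdivision of $K_5$ with at most $n+1$ vertices to a planar graph. This contradicts Lemma 3.2. ∎

## 5 Connection to logic

Kolaitis and Vardi showed that the *directed* two disjoint paths problem, which is NP-complete, cannot be expressed in Datalog with inequalities [9]. Afrati, Cosmadakis and Yannakakis used monotone circuit lower bounds to show that this language also misses some monotone queries computable in polynomial time [2]. Their method applies to our problems.

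We allow programs to use arbitrary built-in relations on $[n]$, such as a linear order or arithmetic, together with their complements. The edge relation must occur positively.

**Corollary 5.1.** *None of the following can be expressed in Datalog with inequalities, even with arbitrary built-in relations: non-planarity, containment of a fixed non-planar minor, and the undirected $r$ disjoint paths problem for $r\ge2$.*

*Proof.* On the universe $[n]$, a fixed program has polynomially many ground atoms and ground rules, and it reaches its fixed point in polynomially many rounds. Inequalities and built-in atoms become constants. Unfolding the rounds gives a monotone circuit of polynomial size, contrary to Theorems 3.1, 4.2 and 4.4. ∎

It also follows that the number of pebbles in Lemma 3.2 has the right order. If $o(\log n)$ pebbles sufficed for $K_5$ and $K_{3,3}$, then the proof of Theorem 3.4 would give monotone circuits of size $n^{o(\log n)}$ for non-planarity.

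## 6 Conclusion

We determined the monotone circuit complexity of non-planarity, of exceeding a fixed orientable genus, and of the two disjoint paths problem, in each case up to the constant in the exponent. We also characterized the minor-closed classes whose complements have monotone circuits of polynomial size.

For general excluded minors and for three or more disjoint paths, we proved only the lower bound. It remains open whether all these problems have monotone circuits of quasi-polynomial size. Non-orientable surfaces are a natural first case. There the faces depend on whether a long path reverses orientation, and this cannot be read from its frozen ends.

## References

1. A. Adler, C. Daskalakis and E. D. Demaine. The complexity of Hex and the Jordan curve theorem. In *ICALP*, 2016.
2. F. Afrati, S. S. Cosmadakis and M. Yannakakis. On Datalog vs. polynomial time. *J. Comput. Syst. Sci.* 51, 1995.
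3. N. Alon and R. B. Boppana. The monotone circuit complexity of Boolean functions. *Combinatorica* 7, 1987.
4. R. Alweiss, S. Lovett, K. Wu and J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.* 194, 2021.
5. B. Cavalar, M. Göös, A. Riazanov, A. Sofronova and D. Sokolov. Monotone circuit complexity of matching. arXiv:2507.16105, 2025.
6. A. Garg, M. Göös, P. Kamath and D. Sokolov. Monotone circuit lower bounds from resolution. *Theory of Computing* 16, 2020.
7. A. Hollender, G. Maystre and K. Risse. On cutting cakes and crossing curves. arXiv:2606.13980, 2026.
8. J. Hopcroft and R. Tarjan. Efficient planarity testing. *J. ACM* 21, 1974.
9. P. G. Kolaitis and M. Y. Vardi. On the expressive power of Datalog: tools and a case study. *J. Comput. Syst. Sci.* 51, 1995.
10. S. Lovett, R. Meka, I. Mertz, T. Pitassi and J. Zhang. Lifting with sunflowers. In *ITCS*, 2022.
11. B. Mohar and C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
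12. P. Nguyen and S. Cook. The complexity of proving the discrete Jordan curve theorem. *ACM Trans. Comput. Log.* 13, 2012.
13. A. A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. *Dokl. Akad. Nauk SSSR* 281, 1985.
14. A. A. Razborov. Lower bounds on monotone complexity of the logical permanent. *Math. Notes* 37, 1985.
15. N. Robertson and P. D. Seymour. Graph minors. V. Excluding a planar graph. *J. Combin. Theory Ser. B* 41, 1986.
16. N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
17. N. Robertson and P. D. Seymour. Graph minors. XX. Wagner's conjecture. *J. Combin. Theory Ser. B* 92, 2004.
18. B. Rossman. The monotone complexity of $k$-clique on random graphs. *SIAM J. Comput.* 43, 2014.
19. P. D. Seymour. Disjoint paths in graphs. *Discrete Math.* 29, 1980.
20. É. Tardos. The gap between monotone and non-monotone circuit complexity is exponential. *Combinatorica* 8, 1988.
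21. C. Thomassen. 2-linked graphs. *European J. Combin.* 1, 1980.
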